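\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{obs}[teo]{Remark}
\newtheorem{defnc}[teo]{Definition}
\newtheorem{coro}[teo]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\qed}{\hfill \fbox{}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\btau}{\overline{\tau}}
\newcommand{\rmax}{\mathop{\widetilde{\max}}}

\begin{document}

\title{On isolated zeros of complete holomorphic vector fields on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A holomorphic vector field is complete when its flow is defined for all complex times. This global condition restricts the germ of the vector field at its zeros. Ghys asked whether the second jet of a complete vector field can vanish at an isolated zero; see \cite{reb96} and the surveys \cite{rr-survey}, \cite{reis}. On Stein manifolds, and in particular on $\C^n$, the natural form of the question is sharper: can the {\it linear part} vanish at an isolated zero?

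In dimension two the answer to both questions is no, see \cite{reb96}, \cite{gr} and, for the Stein case, also \cite[Lemma 6]{isy}. The proof restricts the vector field to a separatrix, which exists by the theorem of Camacho and Sad \cite{cs}. In higher dimensions separatrices need not exist \cite{gml}, and this argument breaks down. The best result on the Stein question that we know beyond surfaces is due to Rebelo and Reis \cite{rr}, cf.\ \cite{rr-survey}: the linear part does not vanish if the manifold has dimension three and the vector field belongs to a finite-dimensional Lie algebra of complete vector fields of dimension at least two. There is also an algebraic precedent. By a theorem of Bia{\l}ynicki-Birula \cite{bb}, an algebraic action of $(\C,+)$ on an irreducible affine variety of positive dimension has no isolated fixed point.

This paper settles the Stein question in every dimension and with no additional symmetry. We prove that the linear part at an isolated zero is not even nilpotent. The existence of a separatrix then comes out as a consequence.

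The point of view resembles that of Rebelo's work \cite{source} on foliated closed currents, which builds on \cite{blm}. There a closed positive current is confronted with a $1$-form, defined only along the leaves, that measures the contraction of the holonomy. The two are shown to be compatible only in the presence of a special leaf. We set up a confrontation of the same kind at a singular point $p$. Let $e^{-\psi(q)}$ measure the complex time that the orbit of $q$ spends near $p$. Our closed positive current is $dd^c\psi$. Our leafwise form is the restriction of $\partial\psi$ to the orbits, which measures the rate at which the remaining time contracts. Two facts are opposed to each other:
\begin{itemize}
\item if the linear part at $p$ is nilpotent, then $(dd^c\psi)^n$ has a positive mass at $p$;
\item if the pieces of orbits near $p$ have no holes, then the leafwise form can be cancelled by a correction of bounded size, and this forces the mass to vanish.
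\end{itemize}
On a Stein manifold holes are excluded by the maximum principle. Unlike the currents of \cite{source}, ours is not invariant, and no result of that paper is used.

The cancellation is the mechanism of Bott's vanishing theorem \cite{bott}, \cite{baumbott}. Deroin and Guillot \cite{dg} use the same mechanism for index formulas of foliated affine structures on compact manifolds. The study of holomorphic flows through the plurisubharmonic variation of conformal invariants of their orbits goes back to Yamaguchi \cite{yama} and Suzuki \cite{suzuki}, and was developed by Brunella \cite{brunella}. What we add is a way of running Bott's argument at an arbitrary isolated zero without resolving the singularity. The time scale is treated as an extra complex variable, and the error terms are averaged over many scales.

We can now state the results.

\vspace{0.2cm}

\noindent {\bf Theorem A} (Main Theorem): {\sl Let $X$ be a complete holomorphic vector field on a Stein manifold $M$ of dimension $n\geq 1$, and let $p$ be an isolated zero of $X$. Then the linear part of $X$ at $p$ has a non-zero eigenvalue. The same holds on any complex manifold $M$ carrying a continuous plurisubharmonic function with a strict local minimum at $p$.}

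\vspace{0.2cm}

Theorem A follows from a statement valid on every complex manifold, compact or not. Admissible neighborhoods are defined in Section 2.1; small coordinate balls are examples.

\vspace{0.2cm}

\noindent {\bf Theorem B} (Complement to Main Theorem): {\sl Let $X$ be a complete holomorphic vector field on a complex manifold, with flow $\varphi_t$. Let $p$ be an isolated zero at which the linear part of $X$ is nilpotent. Then every admissible neighborhood $U$ of $p$ contains a point $q$ such that the connected component of $0$ in $\{t\in\C \, ;\, \varphi_t(q)\in U\}$ is not simply connected.}

\vspace{0.2cm}

Two consequences are drawn in Section 7. The Camacho--Sad theorem holds in every dimension for complete vector fields on Stein manifolds. Also, an automorphism of a Stein manifold with an isolated unipotent fixed point is never the time-one map of a holomorphic flow. We do not answer Ghys's question on arbitrary manifolds, where holes do occur.

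The paper is organized as follows. Section 2 contains the definitions and the classical theorems that we use. The function $\psi$ is constructed in Section 3, and the form that cancels its leafwise derivative in Section 4. Section 5 contains the mass estimates. Theorem B is proved in Section 6. The remaining proofs and some examples are in Section 7.

\section{Preliminaries}

\subsection{Generalities about complete vector fields}

Let $X$ be a complete holomorphic vector field on a complex manifold $M$ of dimension $n$, and let $\varphi_t$, $t\in\C$, be its flow. Let $p$ be an isolated zero of $X$. We use local coordinates in which $p=0$ and write $A$ for the linear part of $X$ at $0$.

\begin{defnc}
\label{admissible}
Let $B$ be a coordinate ball centered at $0$ such that $X$ has no zero in $\overline{B}\setminus\{0\}$. Let $\Phi$ be a continuous plurisubharmonic function on a neighborhood of $\overline{B}$, with $\Phi(0)=0$ and $\Phi>0$ on $\overline{B}\setminus\{0\}$. For $0<\epsilon<\min_{\partial B}\Phi$, the connected component $U$ of $0$ in $B\cap\{\Phi<\epsilon\}$ is called an admissible neighborhood of $p$.
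\end{defnc}

Note that $\overline{U}\subset B$ and that $\Phi=\epsilon$ on $\partial U$. Fix such a neighborhood and set $U^*=U\setminus\{0\}$. The {\it time domain} $\Omega_q$ of $q\in U$ is the connected component of $0$ in $\{t\in\C\, ;\, \varphi_t(q)\in U\}$. Clearly
\begin{equation}
\Omega_{\varphi_t(q)}=\Omega_q-t \qquad \mbox{for } t\in\Omega_q \, . \label{translation}
\end{equation}
If $q\in U^*$, then $\Omega_q\neq\C$ by Liouville's theorem. We denote by $r(q)$ the distance from $0$ to $\partial\Omega_q$.

\begin{lema}
\label{radius}
There is a constant $C$ such that $r(q)\leq C/|X(q)|$ on $U^*$. If $A$ is nilpotent, there is $c>0$ such that $r(q)\geq c\,|q|^{-\delta}$ near $0$, where $\delta=1/(2n-1)$.
\end{lema}

\noindent {\it Proof}. The first assertion is Cauchy's inequality for the bounded map $t\mapsto\varphi_t(q)$ on the disc $|t|<r(q)$.

Suppose that $A^n=0$. Choose $C\geq1$ such that $|X(q)-Aq|\leq C|q|^2$ on $B$, and $\Vert e^{tA}\Vert\leq CT^{n-1}$ whenever $T\geq1$ and $|t|\leq T$. Let $T\geq 1$ and $0<|q|\leq c_1T^{-(2n-1)}$, and set $\varrho=2CT^{n-1}|q|$. If the constant $c_1$ is small enough, the closed ball of radius $\varrho$ lies in $U$ and $C^2T^n\varrho<1/2$. Let $|t|\leq T$, and suppose that the orbit of $q$ stays in this ball along the segment $[0,t]$. Variation of constants gives
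$$
|\varphi_t(q)|\leq CT^{n-1}|q|+C^2T^n\varrho^2<\varrho \, .
$$
Hence the orbit cannot reach the boundary of the ball for $|t|\leq T$, and so $r(q)\geq T$.\qed

\subsection{Closed currents and their mass at a point}

We set $d^c=\frac{i}{2\pi}(\dbar-\partial)$. Thus $dd^c=\frac{i}{\pi}\partial\dbar$, and $(dd^c\log|q|)^n$ is the unit mass at $0$. The symbol $\rmax$ denotes a regularized maximum \cite[I.5.18]{demailly}. It is smooth, convex and non-decreasing in each variable, and we choose it so that it equals the largest of its arguments whenever the latter exceeds the others by at least $1/20$.

In this paragraph $\psi$ is a smooth plurisubharmonic function on $U^*$ such that
\begin{equation}
\begin{array}{l}
\psi \mbox{ is bounded from below outside every neighborhood of } 0, \\[1mm]
\psi(q)\leq\delta\log|q|+C \mbox{ near } 0, \mbox{ for some } \delta>0 \mbox{ and some } C .
\end{array}
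\label{pole}
\end{equation}
The sets $U_a=\{\psi<a\}\cup\{0\}$ form a basis of neighborhoods of $0$. Fix $a_0$ such that $U_{a_0}$ is relatively compact in $U$. For $a\leq a_0$, a {\it model of $\psi$ on $U_a$} is a smooth plurisubharmonic function on $U_a$ that coincides with $\psi$, up to an additive constant, outside a compact subset of $U_a$. The function $\rmax(\psi,a-3)$ is an example. By Stokes' theorem, the finite number
$$
\nu(a)=\int_{U_a}dd^cu_1\wedge\cdots\wedge dd^cu_n
$$
does not depend on the choice of the models $u_1,\ldots,u_n$.

\begin{lema}
\label{mass}
For $a\leq a_0$ we have $(\delta/2)^n\leq\nu(a)\leq\nu(a_0)$. Moreover
$$
\int_{U_{a_0}\setminus\{0\}}(dd^c\psi)^n\leq\nu(a_0) \, .
$$
\end{lema}

\noindent {\it Proof}. The model $\rmax(\psi,a-3)$ serves on both $U_a$ and $U_{a_0}$. Therefore
$$
\nu(a_0)-\nu(a)=\int_{\{a\leq\psi<a_0\}}(dd^c\psi)^n \, ,
$$
which gives the two upper bounds. For the lower bound, let $0<s\leq1$ and put $h_s=\frac{\delta}{4}\log(|q|^2+s^2)-C'$. Take $C'$ so large that $h_1<a-3$ on $U$. By (\ref{pole}) there is a ball $B'\subset U_a$ about $0$, independent of $s$, on which $h_s>\psi+1$. Then $\rmax(\psi,h_s)$ is a model that equals $h_s$ on $B'$. Hence $\nu(a)\geq\int_{B'}(dd^ch_s)^n$, and the right side tends to $(\delta/2)^n$ as $s\to0$.\qed

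\subsection{Brief review of some classical theorems}

Let $\Omega\subsetneq\C$ be a simply connected domain and let $g$ be a conformal map from $\Omega$ onto the unit disc. The Poincar\'e density $\lambda_\Omega=|g'|/(1-|g|^2)$ satisfies
\begin{equation}
\partial_t\partial_{\overline{t}}\log\lambda_\Omega=\lambda_\Omega^2 \, , \qquad
{\rm dist}\,(t,\partial\Omega)\leq\frac{1}{\lambda_\Omega(t)}\leq4\,{\rm dist}\,(t,\partial\Omega) \, . \label{koebe}
\end{equation}
The inequalities are those of Schwarz and Koebe. The Bergman kernel of $\Omega$ on the diagonal is $\lambda_\Omega^2/\pi$. We also need the three theorems below.

\begin{teo}
\label{kernel}
{\rm ({\bf Carath\'eodory}, see \cite[Theorem 1.8]{pomm})} Let $\Omega$ and $\Omega_j$, $j\geq 1$, be simply connected domains, different from $\C$ and containing $0$. Suppose that every compact subset of $\Omega$ lies in $\Omega_j$ for large $j$, and that every point of $\partial\Omega$ is a limit of points $t_j\in\partial\Omega_j$. Then the Riemann maps normalized at $0$ converge locally uniformly. In particular $\lambda_{\Omega_j}(0)\to\lambda_\Omega(0)$.
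\end{teo}

\begin{teo}
\label{bergman}
{\rm (\cite{my}, \cite[Theorem 1.1]{bern})} Let $D\subset\C\times\C^n$ be a pseudoconvex domain, and let $K_q$ be the Bergman kernel of the slice $\{t\, ;\,(t,q)\in D\}$. Then $\log K_q(t,t)$ is plurisubharmonic on $D$ or identically $-\infty$.
\end{teo}

\begin{teo}
\label{richberg}
{\rm ({\bf Richberg} \cite{rich}, see \cite[I.5.21]{demailly})} A continuous strictly plurisubharmonic function on a complex manifold is a uniform limit of smooth strictly plurisubharmonic functions.
\end{teo}

\section{The structure of the time domains around a nilpotent zero}

From here to the end of Section 6 we assume that Theorem B fails for $U$. In other words, we work under the following hypothesis.

\vspace{0.2cm}

\noindent {\it Standing assumption}: $A$ is nilpotent, and $\Omega_q$ is simply connected for every $q\in U$.

\vspace{0.2cm}

For $q\in U^*$ we define $\psi_0(q)=\log\lambda_{\Omega_q}(0)$.

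\begin{prop}
\label{potential}
The function $\psi_0$ has the following properties.
\begin{enumerate}
\item It is continuous and plurisubharmonic on $U^*$, and it satisfies (\ref{pole}).
\item If $|t|\leq e^{-\psi_0(q)}/8$, then $\varphi_t(q)\in U^*$ and $|\psi_0(\varphi_t(q))-\psi_0(q)|\leq3$.
\item The function $t\mapsto\psi_0(\varphi_t(q))$ is smooth on $\Omega_q$, and
$$
\partial_t\partial_{\overline{t}}\,\psi_0(\varphi_t(q))=e^{2\psi_0(\varphi_t(q))} \, .
$$
\end{enumerate}
\end{prop}

\noindent {\it Proof}. By (\ref{translation}) we have $\psi_0(\varphi_t(q))=\log\lambda_{\Omega_q}(t)$. Thus (\ref{koebe}) gives item 3, together with
$$
r(q)\leq e^{-\psi_0(q)}\leq4\,r(q) \, .
$$
These inequalities and Lemma \ref{radius} imply (\ref{pole}). If $|t|\leq e^{-\psi_0(q)}/8$, then $|t|\leq r(q)/2$, so $r(\varphi_t(q))$ lies between $r(q)/2$ and $3r(q)/2$. Hence $e^{\psi_0(q)-\psi_0(\varphi_t(q))}$ lies between $1/8$ and $6$. This proves item 2.

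To prove continuity, let $q_j\to q$ in $U^*$. A compact subset of $\Omega_q$ is contained in a compact connected subset containing $0$, and hence in $\Omega_{q_j}$ for large $j$. Now let $t_0\in\partial\Omega_q$ and consider a small disc about $t_0$. On this disc $\Phi(\varphi_t(q))$ is subharmonic. It equals $\epsilon$ at $t_0$, and it is smaller than $\epsilon$ at some point $t_1\in\Omega_q$. By the maximum principle it is larger than $\epsilon$ at some point $t_2$. For large $j$ we have $t_1\in\Omega_{q_j}$ and $t_2\notin\Omega_{q_j}$, so the disc meets $\partial\Omega_{q_j}$. Theorem \ref{kernel} shows that $\psi_0(q_j)\to\psi_0(q)$.

Finally, consider the open set
$$
D'=\{(t,q)\in\C\times U\, ;\,\varphi_t(q)\in U\}\subset\C^{n+1} \, .
$$
Each point of $\partial D'$ is the center of a ball $W$ on which both $q$ and $\varphi_t(q)$ stay in $B$. The set $D'\cap W$ is a union of connected components of the subset of $W$ where $\max\{\Phi(q),\Phi(\varphi_t(q))\}<\epsilon$. It is therefore pseudoconvex. Since pseudoconvexity is a local property of the boundary, $D'$ is pseudoconvex. Let $D$ be the component of $D'$ containing $\{0\}\times U$. The component of $0$ in the slice of $D$ over $q$ is $\Omega_q$. Hence $K_q(0,0)=e^{2\psi_0(q)}/\pi$ for $q\in U^*$, and $\psi_0$ is plurisubharmonic by Theorem \ref{bergman}.\qed

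\section{Time scales and a form vanishing along the orbits}

Let $0<\epsilon_1\leq1$; its value will be fixed in Lemma \ref{determinant}. Add a small multiple of $|q|^2$ to $\psi_0$ and apply Theorem \ref{richberg}. This gives a smooth strictly plurisubharmonic function $\psi$ on $U^*$ with
$$
|\psi-\psi_0|\leq\epsilon_1 \, .
$$
It satisfies (\ref{pole}), so Section 2.2 applies to it.

We introduce a variable $w\in\C^*$, which plays the role of a unit of time, and we set
$$
\ell=\log|w| \, , \qquad \Psi(q,w)=\psi(q)+\ell+8 \, .
$$
With $\ell_0=-4-a_0$, define
$$
P=\{(q,w)\in U^*\times\C^*\, ;\,\ell>\ell_0,\ \Psi<4\} \, , \qquad S=\{(q,w)\in P\, ;\,|\Psi|\leq1\} \, .
$$
The slice of $P$ over $w$ is $U_{-4-\ell}\setminus\{0\}$. The slice $S_w$ of $S$ is a compact shell around $0$, which shrinks to $0$ as $w\to\infty$. On $P$ we have the holomorphic vector fields
$$
Y=wX \, , \qquad R=w\,\partial/\partial w \, .
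$$
They have no zeros, and $Y$ is tangent to the slices. They act on smooth functions as derivations of type $(1,0)$; for instance $R\Psi=1/2$.

On $P$ we have $|w|<e^{-3}e^{-\psi_0(q)}$. By item 2 of Proposition \ref{potential}, for $|\tau|\leq1$ the function
$$
f_\tau(q,w)=\psi(\varphi_{\tau w}(q))+\ell+8
$$
is well defined on $P$, and
\begin{equation}
|f_\tau-\Psi|\leq5 \, . \label{five}
\end{equation}
It is smooth in $(\tau,q,w)$ and plurisubharmonic in $(q,w)$. Since the flow preserves $X$,
\begin{equation}
Yf_\tau=\partial_\tau f_\tau \, , \qquad Rf_\tau=\tau\,\partial_\tau f_\tau+\frac12 \, . \label{YR}
\end{equation}

For a bounded measurable function $h$ on the unit disc, put
$$
\langle h\rangle=\int_{|\tau|<1}f_\tau\,h(\tau)\,d{\rm Area}(\tau) \, .
$$
This is a smooth function on $P$. Fix a smooth function $\zeta\geq0$, not identically zero, with compact support in the open unit disc. Define
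$$
g_1=\langle\partial_{\btau}\zeta\rangle \, , \qquad g_2=\langle\partial_{\btau}(\btau\zeta)\rangle \, ,
$$
$$
m_0=\langle\partial_\tau\partial_{\btau}\zeta\rangle \, , \qquad
m_1=\langle\partial_\tau\partial_{\btau}(\tau\zeta)\rangle \, , \qquad
m_2=\langle\partial_\tau\partial_{\btau}(|\tau|^2\zeta)\rangle \, .
$$
Integration by parts shows that $m_0,m_1,m_2$ are the integrals of $1,\tau,|\tau|^2$ against the positive measure $\mu=\zeta\,\partial_\tau\partial_{\btau}f_\tau\,d{\rm Area}$. In the same way, (\ref{YR}) gives
\begin{equation}
Yg_1=-m_0 \, , \qquad Rg_1=-m_1 \, , \qquad Yg_2=-\overline{m}_1 \, , \qquad Rg_2=-m_2 \, . \label{moments}
\end{equation}
Consider the determinant
$$
\Delta=m_0m_2-|m_1|^2=\frac12\iint|\tau-\tau'|^2\,d\mu(\tau)\,d\mu(\tau') \, .
$$

\begin{lema}
\label{determinant}
If $\epsilon_1$ is small enough, then $\Delta$ is bounded from below on $S$ by a positive constant.
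\end{lema}

\noindent {\it Proof}. Let $(q,w)\in S$. Denote by $m_k^0$, $\mu^0$ and $\Delta^0$ the quantities obtained by using $\psi_0$ instead of $\psi$ in the definition of $f_\tau$. By item 3 of Proposition \ref{potential},
$$
\mu^0=\zeta(\tau)\,|w|^2e^{2\psi_0(\varphi_{\tau w}(q))}\,d{\rm Area} \, .
$$
We have $-10\leq\psi_0(q)+\ell\leq-6$. By item 2 of the same proposition, the density of $\mu^0$ lies between $e^{-26}\zeta$ and $e^{-6}\zeta$. Hence the $m_k^0$ are bounded and $\Delta^0\geq c>0$, with constants that depend only on $\zeta$. The definition of $m_k$ involves no derivative of $f_\tau$, so $|m_k-m_k^0|\leq C\epsilon_1$, where $C$ also depends only on $\zeta$. Thus $\Delta\geq c/2$ for small $\epsilon_1$.\qed

\vspace{0.2cm}

We fix such an $\epsilon_1$, and with it $\psi$. On a neighborhood of $S$ we can now define the $(1,0)$-form
\begin{equation}
\sigma=\frac{\overline{m}_1\,\partial g_1-m_0\,\partial g_2}{2\Delta} \, . \label{sigma}
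\end{equation}
It follows from (\ref{moments}) that
\begin{equation}
\sigma(Y)=0 \, , \qquad \sigma(R)=\frac12=\partial\Psi(R) \, . \label{values}
\end{equation}
Thus $\sigma$ agrees with $\partial\Psi$ in the direction of the time scale, but it vanishes along the orbits.

\begin{obs}
{\rm Lemma \ref{determinant} is the step that fails near a small hole. If $\Omega_q$ looks like the complement of a point $t_0$, then $-\log r$ looks like the harmonic function $-\log|t-t_0|$ along the orbit, and the corresponding determinant degenerates.}
\end{obs}

\section{Mass estimates across the time scales}

From now on, $C$ denotes constants that do not depend on the point of $P$, nor on the parameter $L$ introduced below.

If $\eta$ is a bounded probability density on the unit disc, then $\langle\eta\rangle$ is plurisubharmonic, and $|\langle\eta\rangle-\Psi|\leq5$ by (\ref{five}). Every $\langle h\rangle$ is a complex linear combination of at most four functions of this type. Hence there are smooth plurisubharmonic functions $v_1=\Psi,v_2,\ldots,v_J$ on $P$ such that $|v_j-\Psi|\leq5$, and such that $g_1,g_2,m_0,m_1,m_2$ are linear combinations of the $v_j$ with constant coefficients. Set
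$$
v=\sum_{j=1}^Je^{v_j} \, , \qquad \Xi=dd^cv=\sum_{j=1}^Je^{v_j}\left(dd^cv_j+dv_j\wedge d^cv_j\right) \, .
$$
The term with $j=1$ is already positive definite, because $\psi$ is strictly plurisubharmonic and $R\Psi\neq0$. Thus $\Xi$ is a K\"ahler form on $P$. A form is said to be {\it bounded} if its pointwise norm with respect to $\Xi$ is bounded on $S$.

\begin{lema}
\label{bounded}
The forms $\partial\Psi$, $\dbar\Psi$, $\dbar\partial\Psi$, $\sigma$ and $\dbar\sigma$ are bounded.
\end{lema}

\noindent {\it Proof}. On $S$ we have $|v_j|\leq6$. Hence the semi-positive forms $dd^cv_j$ and $dv_j\wedge d^cv_j$ are at most $e^6\,\Xi$, so that $\partial v_j$, $\dbar v_j$ and $\dbar\partial v_j$ are bounded. By (\ref{sigma}), $\sigma=\sum_jb_j(v_1,\ldots,v_J)\,\partial v_j$, where the $b_j$ are fixed rational functions with denominator $\Delta$. By Lemma \ref{determinant}, the $b_j$ and their first derivatives are bounded on the set of values that $(v_1,\ldots,v_J)$ takes on $S$. The statement follows from the chain rule.\qed

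\vspace{0.2cm}

Each slice of $S$ has bounded volume, so a long portion of $S$ might be expected to have a volume proportional to its length. The next proposition shows that this volume is in fact bounded. For $L>\max\{1,\ell_0\}$ put
$$
Z_L=S\cap\{2L\leq\ell\leq3L\} \, .
$$
Recall that $d\ell\wedge d^c\ell$ is the measure $d\ell\,d(\arg w)/2\pi$ on $\C^*$.

\begin{prop}
\label{volumes}
We have
$$
\int_{Z_L}d\ell\wedge d^c\ell\wedge\Xi^n\leq CL \qquad \mbox{and} \qquad \int_{Z_L}\Xi^{n+1}\leq C \, .
$$
\end{prop}

\noindent {\it Proof}. Let $\kappa=2Je^9$ and define two smooth plurisubharmonic functions on $P$ by
$$
\Theta=\rmax\left(\tfrac1{10},\,v,\,\kappa(\Psi-2)\right) , \qquad
\Theta_0=\rmax\left(\tfrac1{10},\,\kappa(\Psi-2)\right)=\theta(\Psi) \, .
$$
Here $\theta$ is convex and $0\leq\theta'\leq\kappa$. From $e^\Psi\leq v\leq Je^{\Psi+5}$ we obtain:
\begin{itemize}
\item $\Theta=v$ on a neighborhood of $S$;
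\item $\Theta=\Theta_0=\kappa(\Psi-2)$ where $\Psi\geq3$;
\item $\Theta=\Theta_0=1/10$ where $\Psi$ is smaller than some constant.
\end{itemize}
In particular, both functions extend smoothly across $\{q=0\}$. Their difference is bounded, and its support is proper over the $w$-plane. On the slice over $w$, the functions $\Theta/\kappa$ and $\Theta_0/\kappa$ are models of $\psi$ on $U_{-4-\ell}$.

Consider the closed positive form
$$
\Sigma=\sum_{j=0}^n(dd^c\Theta)^j\wedge(dd^c\Theta_0)^{n-j} \, .
$$
By Lemma \ref{mass}, the integral of $\Sigma$ over each slice is
\begin{equation}
(n+1)\,\kappa^n\,\nu(-4-\ell)\leq C \, . \label{slices}
\end{equation}
Since $dd^c\Theta=\Xi$ on $S$, the first estimate follows from Fubini's theorem.

For the second estimate, fix a smooth function $k_0:\R\to[0,1]$ with compact support in $(1,4)$ and equal to $1$ on $[2,3]$. Put $k=k_0(\ell/L)$, so that $dd^ck=L^{-2}k_0''(\ell/L)\,d\ell\wedge d^c\ell$. We have
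$$
(dd^c\Theta)^{n+1}-(dd^c\Theta_0)^{n+1}=dd^c(\Theta-\Theta_0)\wedge\Sigma \, .
$$
Stokes' theorem and (\ref{slices}) then give
$$
\int_Pk\,(dd^c\Theta)^{n+1}-\int_Pk\,(dd^c\Theta_0)^{n+1}=\int_P(\Theta-\Theta_0)\,dd^ck\wedge\Sigma\leq\frac{C}{L} \, .
$$
Next, $dd^c\Theta_0=\theta'(\Psi)\,dd^c\psi+\theta''(\Psi)\,d\Psi\wedge d^c\Psi$, and $\psi$ depends only on the $n$ variables $q$. Therefore
$$
(dd^c\Theta_0)^{n+1}=(n+1)\,\theta'(\Psi)^n\,\theta''(\Psi)\,d\ell\wedge d^c\ell\wedge(dd^c\psi)^n \, .
$$
Integrating first in $w$ and using Lemma \ref{mass}, we find
$$
\int_P(dd^c\Theta_0)^{n+1}\leq\kappa^{n+1}\int_{U_{a_0}\setminus\{0\}}(dd^c\psi)^n\leq\kappa^{n+1}\nu(a_0) \, .
$$
Hence $\int_Pk\,(dd^c\Theta)^{n+1}\leq C$. The integrand is non-negative, and it equals $\Xi^{n+1}$ on $Z_L$.\qed

\section{Positive mass vs.\ simply connected time domains}

We now derive a contradiction from the standing assumption. Fix a smooth non-decreasing function $\chi$ on $\R$, equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$. For a smooth $(1,0)$-form $\alpha$ defined near $S$, put
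$$
I(\alpha,w)=\left(\frac{-i}{\pi}\right)^n\int_{S_w}\dbar\big(\chi(\Psi)\big)\wedge\alpha\wedge(\dbar\alpha)^{n-1} \, .
$$
The integrand has compact support in the interior of $S_w$. We compare the values of $I$ on $\partial\Psi$ and on $\sigma$.

\begin{lema}
\label{positive}
There is $c>0$ such that $I(\partial\Psi,w)$ is real and at least $c$ for all large $|w|$.
\end{lema}

\noindent {\it Proof}. On a slice, $\Psi$ and $\psi$ differ by a constant, and so
$$
I(\partial\Psi,w)=\int_{S_w}\chi'(\Psi)\,d\psi\wedge d^c\psi\wedge(dd^c\psi)^{n-1} \, .
$$
Let $a=-7-\ell$, so that $U_a$ corresponds to $\Psi<1$. We compute $\nu(a)$ with the following models. The model $u_1$ is the composition of $\Psi$ with a primitive of $\chi$. The remaining ones are equal to $\rmax(\psi,a-3)$, which coincides with $\psi$ on $S_w$. This gives
$$
\nu(a)=I(\partial\Psi,w)+\int_{S_w\cap U_a}\chi(\Psi)\,(dd^c\psi)^n \, .
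$$
By Lemma \ref{mass} the left side is at least $(\delta/2)^n$. By the same lemma, $(dd^c\psi)^n$ has finite mass on $U_{a_0}\setminus\{0\}$. Since $S_w$ shrinks to $0$, the last integral tends to $0$ as $w\to\infty$.\qed

\vspace{0.2cm}

If $V$ is a holomorphic vector field and $\alpha$ is a $(1,0)$-form, the interior product satisfies
\begin{equation}
\iota_V\dbar\alpha=-\dbar\big(\alpha(V)\big) \, . \label{contraction}
\end{equation}
We shall also use the fact that a form of maximal holomorphic degree is zero if it is annihilated by $\iota_V$ for a non-zero vector $V$ of type $(1,0)$.

\begin{lema}
\label{vanishing}
We have $I(\sigma,w)=0$ for every $w$.
\end{lema}

\noindent {\it Proof}. By (\ref{values}) and (\ref{contraction}), $\iota_Y$ annihilates $\sigma\wedge(\dbar\sigma)^{n-1}$. On a slice this form has bidegree $(n,n-1)$. Since $Y$ is tangent to the slice and has no zeros, the restriction of the form vanishes.\qed

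\begin{lema}
\label{transgression}
There is a smooth bounded $(n,n)$-form $\gamma$ on $P$, supported in $S$, such that $\iota_R\gamma=0$ and
$$
I(\partial\Psi,w)=\int_{S_w}\gamma \qquad \mbox{for every } w \, .
$$
\end{lema}

\noindent {\it Proof}. Put $\beta=\sigma-\partial\Psi$ and $\sigma_s=\partial\Psi+s\beta$, for $0\leq s\leq1$. We have
$$
\frac{d}{ds}\left[\sigma_s\wedge(\dbar\sigma_s)^{n-1}\right]
=n\,\beta\wedge(\dbar\sigma_s)^{n-1}-(n-1)\,\dbar\left[\sigma_s\wedge\beta\wedge(\dbar\sigma_s)^{n-2}\right] ,
$$
the last term being absent if $n=1$. By Stokes' theorem on the slice, that term does not contribute to $\frac{d}{ds}I(\sigma_s,w)$. In view of Lemma \ref{vanishing}, the required equality holds for
$$
\gamma=-n\left(\frac{-i}{\pi}\right)^n\int_0^1\dbar\big(\chi(\Psi)\big)\wedge\beta\wedge(\dbar\sigma_s)^{n-1}\,ds \, .
$$
This form is bounded by Lemma \ref{bounded}. By (\ref{values}), $\beta(R)=0$ and $\sigma_s(R)$ is constant. Hence $\iota_R\dbar\sigma_s=0$ by (\ref{contraction}). The factor $\dbar(\chi(\Psi))$ has type $(0,1)$, so $\iota_R\gamma=0$.\qed

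\vspace{0.2cm}

\noindent {\it Proof of Theorem B}. Suppose that the standing assumption holds. By Lemmas \ref{positive} and \ref{transgression} and Fubini's theorem, for large $L$ we have
\begin{equation}
\int_{Z_L}d\ell\wedge d^c\ell\wedge\gamma\geq cL \, . \label{lower}
\end{equation}
The form $\partial\psi\wedge\gamma$ has bidegree $(n+1,n)$ on $P$ and is annihilated by $\iota_R$. It therefore vanishes. Since $\partial\Psi=\partial\psi+\partial\ell$, we obtain
$$
d\ell\wedge d^c\ell\wedge\gamma=\frac{i}{\pi}\,\partial\ell\wedge\dbar\ell\wedge\gamma=\frac{i}{\pi}\,\partial\Psi\wedge\dbar\ell\wedge\gamma \, .
$$
In the last expression all the factors except $\dbar\ell$ are bounded. Its absolute value is thus at most $C\,|\partial\ell|_\Xi\,\Xi^{n+1}$. Moreover $|\partial\ell|_\Xi^2\,\Xi^{n+1}$ is a constant multiple of $d\ell\wedge d^c\ell\wedge\Xi^n$. The Cauchy--Schwarz inequality and Proposition \ref{volumes} yield
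$$
\left|\int_{Z_L}d\ell\wedge d^c\ell\wedge\gamma\right|
\leq C\left(\int_{Z_L}\Xi^{n+1}\right)^{1/2}\left(\int_{Z_L}d\ell\wedge d^c\ell\wedge\Xi^n\right)^{1/2}
\leq C\sqrt{L} \, .
$$
This contradicts (\ref{lower}) for large $L$, and the theorem is proved.\qed

\section{Proof of the main theorem and consequences}

\noindent {\it Proof of Theorem A}. If $M$ is Stein, choose a holomorphic embedding $E:M\to\C^N$ and take $\Phi=|E-E(p)|^2$. So in either case there is a continuous plurisubharmonic function $\Phi$, defined on all of $M$, with a strict local minimum at $p$. We may assume that $\Phi(p)=0$. Let $U$ be an admissible neighborhood defined by $\Phi$, $B$ and $\epsilon$. Since $\Phi>\epsilon$ on $\partial B$, the set $U$ is a connected component of the subset $\{\Phi<\epsilon\}$ of $M$.

Let $q\in U$ and let $\Gamma$ be a Jordan curve in $\Omega_q$. The function $\Phi(\varphi_t(q))$ is subharmonic on $\C$ and smaller than $\epsilon$ on $\Gamma$. It is therefore smaller than $\epsilon$ on the closed disc bounded by $\Gamma$. The image of this disc under $t\mapsto\varphi_t(q)$ is connected and meets $U$, so it is contained in $U$. Hence the disc lies in $\Omega_q$. This shows that every time domain is simply connected. By Theorem B, the linear part of $X$ at $p$ is not nilpotent.\qed

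\begin{coro}
\label{separatrix}
Under the hypotheses of Theorem A, the vector field $X$ has a smooth separatrix at $p$. More precisely, there are a non-zero eigenvalue $\lambda$ of $A$ and an injective holomorphic immersion $\xi:\C\to M$ such that $\xi(0)=p$ and $\varphi_t(\xi(z))=\xi(e^{\lambda t}z)$ for all $t,z\in\C$.
\end{coro}

\noindent {\it Proof}. Let $\lambda$ be an eigenvalue of $A$ of largest modulus. By Theorem A it is not zero. The matrices $k\lambda\,{\rm Id}-A$, $k\geq2$, are invertible and their inverses are uniformly bounded. Hence the equation $\lambda z\,\xi'(z)=X(\xi(z))$ has a formal solution with $\xi(0)=0$ and with $\xi'(0)$ an eigenvector for $\lambda$. This solution converges by the classical method of majorants. It extends to $\C$ through the formula $\xi(z)=\varphi_{s/\lambda}(\xi(e^{-s}z))$, with $s$ real and large. The extension still satisfies the differential equation, and hence the stated identity. Since $\xi$ is an injective immersion near $0$, that identity shows that it is so on all of $\C$.\qed

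\begin{coro}
Let $F$ be an automorphism of a Stein manifold. Suppose that $F$ has an isolated fixed point $p$ at which all the eigenvalues of its differential equal $1$. Then $F$ is not the time-one map of a complete holomorphic vector field.
\end{coro}

\noindent {\it Proof}. Suppose that $F=\varphi_1$. Every point $\varphi_t(p)$ is fixed by $F$, so $X(p)=0$. The zeros of $X$ are fixed by $F$, so $p$ is an isolated zero. Take $\lambda$ and $\xi$ as in Corollary \ref{separatrix}. Since $e^\lambda$ is an eigenvalue of the differential of $F$ at $p$, we have $e^\lambda=1$. Then $F$ fixes every point of the curve $\xi(\C)$, a contradiction.\qed

\vspace{0.3cm}

\centerline{\sc {\large Examples}}

\vspace{0.2cm}

We end with some examples that show the scope of Theorem A and the need for its hypotheses.

\vspace{0.1cm}

\noindent {\sc Example 1}. Manifolds that are not Stein.

Suppose that $M$ carries a smooth plurisubharmonic function $\Phi_0$ that is strictly plurisubharmonic near $p$. Let $\rho$ be a cut-off function equal to $1$ near $p$ and with small support. For $N$ large, $\exp(N\Phi_0+\rho\log|q|)$ is a continuous plurisubharmonic function that vanishes only at $p$. So Theorem A applies to $M$. This covers all open subsets of Stein manifolds. Complete vector fields lift to covering spaces, so the conclusion also holds if some covering of $M$ has a smooth strictly plurisubharmonic function.

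\vspace{0.1cm}

\noindent {\sc Example 2}. The zero must be isolated.

The vector field $(z_1z_2)^k(z_1\,\partial/\partial z_1-z_2\,\partial/\partial z_2)$ is complete on $\C^2$, because $z_1z_2$ is constant along its orbits. It vanishes to order $2k+1$ at the origin. For $k\geq1$ its zero set is the union of the two axes.

\vspace{0.1cm}

\noindent {\sc Example 3}. Holes do occur.

The vector field $\sum_jz_j^2\,\partial/\partial z_j$ is complete on $(\C P(1))^n$. It has an isolated zero at the origin with vanishing linear part. Take for $U$ the polydisc of radius $\epsilon$ and let $q=(z_1,0,\ldots,0)\in U^*$. Then $\Omega_q=\{|t-1/z_1|>1/\epsilon\}$ is the complement of a closed disc, in agreement with Theorem B.

\vspace{0.1cm}

By Theorem B, a complete vector field with vanishing second jet at an isolated zero would need to have time domains with holes, as in Example 3. Whether this can happen is the part of Ghys's question that is not treated here. We also do not know whether, on a Stein manifold of dimension at least three, the linear part at an isolated zero of a complete vector field must be invertible.

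\end{document}
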